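# Minimal idempotents on affine algebraic groups: a proof of Drinfeld's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Boyarchenko and Drinfeld proved that the minimal idempotents in the equivariant derived category of a unipotent group, which index its L-packets of character sheaves, are exactly those induced from admissible pairs. Deshpande extended this to groups with solvable neutral component. We prove it for every affine algebraic group in every positive characteristic, as conjectured by Drinfeld. We also describe the Hecke category of any Heisenberg idempotent on a connected group in terms of the reductive quotient.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $\Lambda=\overline{\mathbb Q}_\ell$ with $\ell\ne p$. Let $G$ be an affine algebraic group over $k$, possibly disconnected. As in [BD], we replace groups and varieties by their perfections.

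Write $D(G)=D^b_c(G,\Lambda)$, and let $D_G(G)$ be the equivariant derived category for conjugation. Both are monoidal under $X*Y=\mu_!(X\boxtimes Y)$, where $\mu$ is the multiplication. The unit is $\delta=\delta_1$. An *idempotent* is an object $f$ with $f*f\cong f$ (a "weak idempotent" in [BD]). A nonzero idempotent $f\in D_G(G)$ is *minimal* if $f*f'$ is isomorphic to $0$ or $f$ for every idempotent $f'\in D_G(G)$.

Let $H\subset G$ be a connected unipotent subgroup and $\mathcal L$ a multiplicative local system on $H$. Let $G'$ be the normalizer of $(H,\mathcal L)$, and let $U$ be the connected unipotent radical of $G'$. The pair is *admissible* [De1, Def. 2.16] if:

1. $V=U/H$ is commutative.
2. The homomorphism $\varphi_{\mathcal L}:V\to V^*$ to the Serre dual, defined by pulling $\mathcal L$ back along the commutator $U\times U\to H$, is an isogeny.
3. For $g\notin G'$, the restrictions of $\mathcal L$ and ${}^g\mathcal L$ to $(H\cap{}^gH)^\circ$ are not isomorphic.

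An admissible pair is *Heisenberg* if $G'=G$. Put
$$e_{\mathcal L}=\mathcal L[2\dim H]\in D_{G'}(G'),\qquad f_{\mathcal L}=\operatorname{ind}_{G'}^G e_{\mathcal L}\in D_G(G).$$
Here $\operatorname{ind}$ is extension by zero followed by averaging with compact supports over $G/G'$.

### Previous results

For unipotent $G$, Boyarchenko and Drinfeld proved that the $f_{\mathcal L}$ are exactly the minimal idempotents, and that induction identifies their Hecke categories with those of the $e_{\mathcal L}$ [BD, §§1.13–1.16]. Drinfeld conjectured that this holds for all affine $G$ [De1, Conj. 2.22].

The best previous result known to me is due to Deshpande, who proved the conjecture when $G^\circ$ is solvable [De1, Thm. 2.28]. He also reduced the general case to the minimality of Heisenberg idempotents, which he left as a conjecture [De1, Conj. 2.24]. I know of no earlier proof of that minimality even for general reductive groups.

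### New results

**Theorem A.** *Let $G$ be any affine algebraic group over $k$.*

(a) *For every admissible pair, $f_{\mathcal L}$ is a minimal idempotent. It is locally closed, and $\operatorname{ind}_{G'}^G:e_{\mathcal L}D_{G'}(G')\to f_{\mathcal L}D_G(G)$ is a braided monoidal equivalence.*

(b) *Every minimal idempotent in $D_G(G)$ is isomorphic to some $f_{\mathcal L}$.*

(c) *For every nonzero $X\in D(G)$ there is a minimal idempotent $f$ with $f*X\ne0$.*

(d) *If $X\in D_G(G)$ is nonzero, then $X*X\ne0$.*

Parts (a) and (b) are Drinfeld's conjecture. "Locally closed" means that there are an arrow $\delta\to e$ that becomes invertible after convolving with $e$, an inclusion $f\in eD_G(G)$, and an arrow $f\to e$ that becomes invertible after convolving with $f$.

For the second result, let $G$ be connected and $(H,\mathcal L)$ Heisenberg. Put $e=e_{\mathcal L}$, let $\pi:G\to\bar G=G/U$ be the reductive quotient, and let $K$ be the finite group $\ker\varphi_{\mathcal L}$. For $\kappa\in K$ with lift $x\in U$, put $e_\kappa=e*\delta_x$. Then $e_\kappa*e_\lambda\cong e_{\kappa+\lambda}$.

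**Theorem B.** *Each $e_\kappa$ is $G$-equivariant. There is an object $W\in eD_G(G)$ such that $\Psi(F)=\pi^*F\otimes W$ defines monoidal functors*
$$D(\bar G)\to eD_U(G),\qquad D_{\bar G}(\bar G)\to eD_G(G),$$
*and $\Psi[-\dim H]$ is perverse t-exact. Moreover, $(F_\kappa)\mapsto\bigoplus_\kappa e_\kappa*\Psi(F_\kappa)$ gives equivalences*
$$\bigoplus_{\kappa\in K}D(\bar G)\simeq eD_U(G),\qquad \bigoplus_{\kappa\in K}D_{\bar G}(\bar G)\simeq eD_G(G).$$

Such equivalences were known when $\bar G$ is a torus [De1, Thm. 2.26, Prop. 8.10]. The object $W$ is an analogue of the Weil sheaf of Deligne and Gurevich–Hadani [GH] for $\mathrm{Sp}_{2n}\ltimes\mathrm{Heis}$; see [GeL] for characteristic two. Here $p$ is arbitrary, $V$ need not be a vector group, and $G$ need not have a Levi subgroup.

Section 3 treats reductive groups. Sections 4 and 5 construct $W$, and Section 6 deduces Theorem A. Lemma 3.1 is inspired by the use of the retraction $M\otimes M^*\otimes M\to M$ in modular representation theory [BC]. The use of the Springer sheaf to detect objects goes back to Ginzburg and Mirković–Vilonen [MV].

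## 2. Conventions and quoted results

We ignore Tate twists and extend complexes on subvarieties by zero. Smoothness, divisors and rings of functions refer to models of finite type. Our derived categories have finite-dimensional Hom spaces and satisfy the Krull–Schmidt theorem. We use the following standard facts.

**(F1)** Let $X^\vee$ be the pullback of the Verdier dual of $X$ under inversion, and put $X\circledast Y=\mu_*(X\boxtimes Y)$. Then $\operatorname{Hom}(X*Y,\delta)=\operatorname{Hom}(X,Y^\vee)$. The right adjoints of $(-)*Y$ and $Y*(-)$ are $(-)\circledast Y^\vee$ and $Y^\vee\circledast(-)$ respectively [BD, §1.4, §A.1].

**(F2)** If $f\in D_G(G)$, then $f*X\cong X*f$ functorially in $X\in D(G)$.

**(F3)** For a connected group, equivariant perverse sheaves form the full subcategory of perverse sheaves $P$ with $\mathrm{act}^*P\cong\mathrm{pr}^*P$.

**(F4)** Let $N$ be a connected unipotent group. Its homogeneous spaces are affine spaces, and its torsors over affine varieties are trivial. If a semisimple element $t$ normalizes $N$, then $N^t$ is connected and the semisimple elements of $Nt$ form a single $N$-conjugacy class. If $N$ is also commutative, then $N^t\cap(1-t)N=0$. See [Bo, §§9–10].

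We also use four results from the literature. In the first two, $T$ is a torus.

**(R1)** If $0\ne Y\in D(T)$, then $Y*\chi\neq0$ for some multiplicative local system $\chi$ on $T$. This follows from [GL]; see [De2, Lemma 2.1(ii)].

**(R2)** The only idempotents in $D(T)$ are $0$ and $\delta$ [De1, §7].

**(R3)** If $e_{\mathcal L}$ is minimal for every Heisenberg pair on every affine group, then Theorem A(a),(b) hold for every affine group [De1, Rem. 2.25, Thm. 2.29, Rem. 2.30].

**(R4)** For every nonzero $X\in D(G)$ there is an admissible pair with $e_{\mathcal L}*X\ne0$ [De1, §5].

## 3. Reductive groups

We begin with a formal lemma.

**Lemma 3.1.** *Let $\mathcal C$ be a $\Lambda$-linear triangulated category with finite-dimensional Hom spaces. Let $F$ be an exact endofunctor with right adjoint $R$. Suppose that $F^2\cong F$, and that $FRX\cong RFX$ for every object $X$. Then $FX$ is isomorphic to a direct summand of $X$, for every $X$.*

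*Proof.* By uniqueness of adjoints, $R^2\cong R$. Let $\eta:X\to RFX$ be the unit. The map $F\eta$ is a split monomorphism, so $FRFX=FX\oplus Z$ for some $Z$. We have
$$RFX\oplus RZ\cong RFRFX\cong R^2F^2X\cong RFX.$$
Comparing dimensions of endomorphism spaces gives $RZ=0$. Hence $\operatorname{Hom}(FRFX,Z)=\operatorname{Hom}(RFX,RZ)=0$, and so $Z=0$. Thus $F\eta$ is an isomorphism, and
$$FX\cong FRFX\cong RF^2X\cong RFX.$$

Complete $\eta$ to a triangle $X_0\to X\to RFX\to X_0[1]$. Then $FX_0=0$. The object $RX_0$ is a retract of $RFRX_0\cong R^2FX_0=0$, so it vanishes too. Therefore
$$\operatorname{Hom}(RFX,X_0[1])\cong\operatorname{Hom}(FX,X_0[1])=\operatorname{Hom}(X,RX_0[1])=0,$$
and the triangle splits. ∎

For the rest of this section, $G$ is connected reductive. Let $B$ be a Borel subgroup with unipotent radical $N$, and let $\rho:B\to T=B/N$ be the projection. For a multiplicative local system $\chi$ on $T$, write $\chi_B=\rho^*\chi\in D(G)$.

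Call $M\in D(G)$ a *$\chi$-eigenobject* if its pullback under the multiplication $G\times B\to G$ is isomorphic to $M\boxtimes\chi_B$. The object $\chi_B$ is an example. Let $\mathcal C_\chi\subset D(G)$ be the full triangulated subcategory generated by the $\chi$-eigenobjects. For any $A\in D(G)$, proper and smooth base change show that $A*(-)$ and $A\circledast(-)$ preserve eigenobjects. They therefore preserve $\mathcal C_\chi$.

**Lemma 3.2.** *For $A,C\in D(G)$ and $M\in\mathcal C_\chi$, we have*
$$A*(M\circledast C)\cong(A*M)\circledast C.$$

*Proof.* Transport $A\boxtimes M\boxtimes C$ along the automorphism $(a,m,c)\mapsto(a,amc,c)$ of $G^3$. In coordinates $(a,x,c)$ we obtain
$$J=A(a)\otimes M(a^{-1}xc^{-1})\otimes C(c).$$
Let $r$ denote the projections forgetting $a$, and $q$ those forgetting $c$. By the Künneth formulas, the two objects in the lemma are $r_!q_*J$ and $q_*r_!J$.

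Compactify the variable $a$ by an open embedding $j:G\to G^c$, with boundary $\partial$. Let $\bar r$ be the resulting proper extension of $r$. Then $q_*r_!J=\bar r_*q_*j_!J$. It therefore suffices to show that
$$q_*j_!J\ \text{ vanishes on }\ \partial\times G,\tag{1}$$
since then $q_*j_!J=j_!q_*J$. Condition (1) is stable under shifts and cones in $M$, so we may assume that $M$ is an eigenobject.

Factor $q$ as
$$G^c\times G\times G\xrightarrow{\,q'\,}G^c\times G\times B\backslash G\longrightarrow G^c\times G.$$
The second map is proper, so it suffices to show that $q'_*j_!J$ vanishes over $\partial$. This is local on $B\backslash G$.

Over an open set $O\subset B\backslash G$ with a section $\sigma$, write $c=b\sigma(o)$. On both the source and the target of $q'$, replace the coordinate $x$ by $y=x\sigma(o)^{-1}$. Then $a^{-1}xc^{-1}=a^{-1}yb^{-1}$. So on $(G^c\times G)\times(B\times O)$ we have
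$$j_!J\cong j_!\big(A(a)\otimes M(a^{-1}y)\big)\boxtimes\big(\chi_B(b^{-1})\otimes C(b\sigma(o))\big),$$
and $q'=\mathrm{id}\times\mathrm{pr}_O$. By the Künneth formula, $q'_*$ leaves the first factor unchanged. That factor vanishes over $\partial$. ∎

**Lemma 3.3.** *Let $X\in D(G)$.*

(a) *If $X*\chi_B$ vanishes on a coset $xB$ for every $\chi$, then so does $X*\Lambda_N$.*

(b) *If $X*\Lambda_{N'}=0$ for every conjugate $N'$ of $N$, then $X=0$.*

*Proof.* (a) Translate so that $x=1$, and put $Y=\rho_!(X|_B)$. Then $(X*\chi_B)|_B=\rho^*(Y*\chi)$ and $(X*\Lambda_N)|_B=\rho^*Y$. Now apply (R1).

(b) Let $\mathrm{Spr}=\operatorname{av}_{G/B}\Lambda_N\in D_G(G)$ be the direct image of the constant sheaf under the Springer map $G\times^BN\to G$. This map is proper and semismall, its source is smooth of dimension $2\dim N$, and its fibre over $1$ has dimension $\dim N$. By the decomposition theorem [BBD],
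$$\delta[-2\dim N]\ \text{ is a direct summand of }\ \mathrm{Spr}.\tag{2}$$
The object $X*\mathrm{Spr}$ is the direct image of a complex on $G/B\times G$ whose restrictions to the slices $\{gB\}\times G$ are the objects $X*\Lambda_{gNg^{-1}}$. So $X*\mathrm{Spr}=0$, and (2) gives $X=0$. ∎

**Proposition 3.4.** *The only idempotents in $D_G(G)$ are $0$ and $\delta$.*

*Proof.* Let $f$ be an idempotent and put $F=f*(-)$. By (F1) and (F2), the right adjoint of $F$ on $D(G)$ is
$$R\cong f^\vee\circledast(-)\cong(-)\circledast f^\vee.$$
The first expression shows that $R$ preserves $\mathcal C_\chi$. The second, together with Lemma 3.2, gives $FRM\cong RFM$ for all $M\in\mathcal C_\chi$. By Lemma 3.1, $f*\chi_B$ is a summand of $\chi_B$. In particular it is supported on $B$, for every $\chi$.

Let $e_N=\Lambda_N[2\dim N]$. The object $f*e_N$ is an idempotent by (F2), and it is supported on $B$ by Lemma 3.3(a). Hence $Y=\rho_!(f*e_N)$ is an idempotent in $D(T)$, and $f*e_N\cong\rho^*Y[2\dim N]$. By (R2), $f*\Lambda_N$ is isomorphic to $0$ or $\Lambda_N$. In the first case, equivariance and Lemma 3.3(b) give $f=0$.

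In the second case the isomorphism is $B$-equivariant by (F3). The projection formula gives
$$f*\mathrm{Spr}\cong\operatorname{av}_{G/B}(f*\Lambda_N)\cong\mathrm{Spr}\quad\text{in }D_G(G).$$
Moreover, $F$ kills no nonzero object $X\in D_G(G)$. Indeed, $X*\Lambda_N\cong X*f*\Lambda_N$, so $FX=0$ implies $X=0$ by Lemma 3.3(b).

Write $\mathrm{Spr}=S_1\oplus\dots\oplus S_n$ with each $S_i$ indecomposable. The $n$ nonzero objects $FS_i$ also have direct sum $\mathrm{Spr}$, so they are its indecomposable summands. By (2), $\delta\cong f*S$ for some $S\in D_G(G)$. Hence $f\cong f*f*S\cong f*S\cong\delta$. ∎

The next result will be needed for disconnected groups.

**Proposition 3.5.** *If $0\neq A\in D(G)$, then $A*Y*A\ne0$ for some $Y\in D(G)$.*

*Proof.* By Lemma 3.3 we can choose $B$ and $\chi$ so that $M=A*\chi_B\ne0$. If the proposition fails for $A$, then $M*M^\vee*M=0$.

Let $R=(-)\circledast M^\vee$ be the right adjoint of $(-)*M$. Then $M^\vee=R\delta$ is a retract of $R(R\delta*M)=(M^\vee*M)\circledast M^\vee$. The object $M^\vee*M$ lies in $\mathcal C_\chi$. By Lemma 3.2, $M*M^\vee$ is therefore a retract of $(M*M^\vee*M)\circledast M^\vee=0$. This contradicts $\operatorname{Hom}(M*M^\vee,\delta)=\operatorname{End}(M)\neq0$. ∎

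## 4. Rank one local systems on reductive groups

For a smooth connected variety $X$, let $P(X)$ be the group of isomorphism classes of rank one local systems on $X$. A compact subgroup of $\Lambda^\times$ is the product of a finite $p$-group and a profinite group of order prime to $p$. This gives a functorial decomposition $P=P_p\times P'$, where $P_p(X)\cong H^1(X,\mathbb Q_p/\mathbb Z_p)$. The Künneth formula for coefficients of order prime to $p$ gives $P'(X\times Y)=P'(X)\times P'(Y)$.

**Lemma 4.1.** *Let $\bar G$ be connected reductive.*

(a) *For a finite cover of $\bar G$ by nonempty open sets $O_i$, every Čech cocycle $\mathcal E_{ij}\in P(O_i\cap O_j)$ is a coboundary.*

(b) *Suppose that $c\in P(\bar G^2)$ satisfies $c(x,y)c(xy,z)=c(y,z)c(x,yz)$ in $P(\bar G^3)$. Then $c(x,y)=\mathcal E(x)\mathcal E(y)\mathcal E(xy)^{-1}$ for some $\mathcal E\in P(\bar G)$.*

(c) *Let $Y$ be smooth, connected and affine. Suppose that $\mathcal E\in P(Y\times\bar G)$ satisfies $\mathcal E(y,xx')=\mathcal E(y,x)\mathcal E(y,x')$ in $P(Y\times\bar G^2)$. If $\mathcal E$ has $p$-power order, or is trivial on some $\{y_0\}\times\bar G$, then $\mathcal E$ is trivial.*

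*Proof.* We treat the two factors of $P$ separately.

*The factor $P_p$.* Let $A=\mathbb Z/p^m$ with $m$ large. By Artin–Schreier theory, $H^2(X,A)=0$ for affine $X$.

For (a), let $\epsilon$ be the map from the étale site of $\bar G$ to its Zariski site. Constant Zariski sheaves on irreducible spaces are flasque. The Leray spectral sequence therefore identifies the sections of $R^1\epsilon_*A$ over an open set $O$ with $H^1(O,A)$. It also embeds $H^1_{\rm Zar}(\bar G,R^1\epsilon_*A)$ in $H^2(\bar G,A)=0$. This proves (a).

For (b) and (c), consider the complex $C^n=H^1(Y\times\bar G^n,A)$, $n\ge0$, with the differential of group cohomology for the trivial action on $Y$. Its first differential $C^0\to C^1$ is zero. So both claims follow if $C^\bullet$ is exact in positive degrees.

For $m=1$, Artin–Schreier theory gives an exact sequence of complexes
$$0\to\mathbb F_p^\bullet\to\mathcal O(Y\times\bar G^\bullet)\xrightarrow{u\mapsto u^p-u}\mathcal O(Y\times\bar G^\bullet)\to C^\bullet\to0.$$
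The complex $\mathbb F_p^\bullet$ of constants is exact in positive degrees. The two middle complexes have cohomology $\mathcal O(Y)\otimes H^\bullet(\bar G,k)$, where $H^\bullet$ denotes rational cohomology. This vanishes in positive degrees by Kempf's theorem [Ja, II.4]. Hence $C^\bullet$ is exact in positive degrees.

The general case follows by induction on $m$. For connected affine $X$, the sequence
$$0\to H^1(X,\mathbb Z/p)\to H^1(X,\mathbb Z/p^m)\to H^1(X,\mathbb Z/p^{m-1})\to0$$
is exact, which gives the inductive step.

*The factor $P'$.* In (b), write $c=c_1\boxtimes c_2$. Setting $y=1$ gives $c_1(x)=c_2(z)$ in $P(\bar G^2)$, so $c$ is trivial. In (c), $\mathcal E$ is trivial on $Y\times\{1\}$ by multiplicativity. Its $P'$-component is also trivial on $\{y_0\}\times\bar G$, and hence is trivial.

For (a), let $\Xi$ be the group of Kummer local systems $\mathcal K_\xi$ on $\mathbb G_m$. It is the group of continuous characters $\prod_{r\ne p}\mathbb Z_r(1)\to\Lambda^\times$, and it is divisible.

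An element of $P'(O)$, with $O\subset\bar G$ a nonempty open set, is tamely ramified. It therefore has a residue $\operatorname{res}_D\in\Xi$ along each prime divisor $D$ of $\bar G$. By purity of the branch locus, it extends to a larger open set exactly when its residues along the divisors meeting that set vanish. The extension is unique. For a nonzero rational function $u$, we have $\operatorname{res}_D(u^*\mathcal K_\xi)=\operatorname{ord}_D(u)\,\xi$.

Put $\xi_D=\operatorname{res}_D\mathcal E_{i1}$, for any $i$ such that $O_i$ meets $D$. By the cocycle condition this is independent of $i$. Since $\operatorname{Pic}(\bar G)$ is finite and $\Xi$ is divisible, $\operatorname{Pic}(\bar G)\otimes\Xi=0$. So we can write
$$\sum_DD\otimes\xi_D=\sum_a\operatorname{div}(u_a)\otimes\xi_a.$$
Then $\mathcal E_{i1}\otimes\bigotimes_au_a^*\mathcal K_{\xi_a}^{-1}$ extends to some $\mathcal E_i\in P'(O_i)$, and $\mathcal E_{ij}=\mathcal E_i\mathcal E_j^{-1}$. ∎

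## 5. Proof of Theorem B

In this section $G$ is connected and the notation is that of Theorem B. Put $h=\dim H$. The local system $\mathcal L$ is $G$-equivariant. The connected group $G$ acts trivially on the finite subgroup $K\subset V$.

### 5.1. Categories over a base

For a morphism of varieties $\alpha:S\to\bar G$, put $G_\alpha=S\times_{\bar G}G$. We write $\pi$ also for the projection $G_\alpha\to S$. Let $\mathcal A(\alpha)\subset D(G_\alpha)$ be the full subcategory of objects $M$ satisfying two conditions:

- the pullback of $M$ under left translation $H\times G_\alpha\to G_\alpha$ is isomorphic to $\mathcal L\boxtimes M$;
- the pullback of $M$ under conjugation $U\times G_\alpha\to G_\alpha$ is isomorphic to $\Lambda\boxtimes M$.

Equivalently, the idempotent arrows $\delta\to e$ on $H$ and $\delta\to\Lambda_U[2\dim U]$ on $U$ become isomorphisms when they act on $M$, by translation and by conjugation respectively (cf. [BD, §2.7]).

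The second description shows that $\mathcal A(\alpha)$ is a thick triangulated subcategory, and that membership can be checked on the fibres $M_s$, $s\in S(k)$. The first shows that these categories are stable under perverse cohomology and under $!$-restriction to subvarieties of $S$. Note that $\mathcal A(\mathrm{id})=eD_U(G)$.

Fibrewise convolution gives an associative product
$$\circ:\mathcal A(\alpha)\times\mathcal A(\beta)\to\mathcal A(\alpha\beta),$$
where $\alpha\beta$ is the pointwise product. It is $D(S)$-bilinear and commutes with pullback in $S$. Its unit is $\Lambda_S\boxtimes e\in\mathcal A(1_S)$, where $1_S$ is the constant map to the identity.

**Lemma 5.1.** *The functor $(F_\kappa)\mapsto\bigoplus F_\kappa\boxtimes e_\kappa$ is an equivalence $\bigoplus_KD(S)\simeq\mathcal A(1_S)$. Each $e_\kappa$ is $G$-equivariant.*

*Proof.* Let $x\in U$. The coset $Hx$ is stable under conjugation by $U$. Since $H$ is an affine space, $F\mapsto F\boxtimes(e*\delta_x)$ identifies $D(S)$ with the complexes on $S\times Hx$ satisfying the first condition.

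For $a\in H$ we have $u(ax)u^{-1}=(uau^{-1})[u,x]x$. So the pullback of $e*\delta_x$ under conjugation is $\mathcal L([u,x])\boxtimes(e*\delta_x)$. The first factor is trivial on $U$ exactly when $x$ maps into $K$. Thus objects of $\mathcal A(1_S)$ are supported over $K$, and the first assertion follows.

If $x$ maps into $K$, the same computation applies to all $g\in G$, with first factor $\mathcal E(g)=\mathcal L([g,x])$. The identity $[gg',x]=g[g',x]g^{-1}\cdot[g,x]$ shows that $\mathcal E$ is multiplicative. It is trivial on $U$, so it descends to a multiplicative local system on $\bar G$. It has $p$-power order because $\mathcal L$ does. By Lemma 4.1(c) it is trivial, and (F3) applies. ∎

Call $M\in\mathcal A(\alpha)$ *invertible* if it has a two-sided inverse for $\circ$ in $\mathcal A(\alpha^{-1})$. Call it *locally invertible* if this holds Zariski locally on $S$. Both properties are preserved by $\circ$ and by pullback in $S$.

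**Lemma 5.2.** *Let $M\in\mathcal A(\alpha)$ be locally invertible.*

(a) *The functor $\Phi_M:(F_\kappa)\mapsto\bigoplus\pi^*F_\kappa\otimes(e_\kappa*M)$ is an equivalence $\bigoplus_KD(S)\simeq\mathcal A(\alpha)$.*

(b) *If $S$ is smooth and connected, every locally invertible object of $\mathcal A(\alpha)$ is isomorphic to $\pi^*\mathcal E\otimes(e_\kappa*M)[n]$ for a unique $(\mathcal E,\kappa,n)\in P(S)\times K\times\mathbb Z$.*

*Proof.* (a) If $M$ is invertible, $\Phi_M$ is the equivalence of Lemma 5.1 followed by $(-)\circ M$. In general, $\Phi_M$ has the right adjoint
$$X\mapsto\big(\pi_*R\mathcal Hom(e_\kappa*M,X)\big)_\kappa,\tag{3}$$
which commutes with restriction to open subsets of $S$. The unit and counit are locally isomorphisms, so they are isomorphisms.

(b) Write the object as $\Phi_M((F_\kappa))$. On $\mathcal A(1_S)$, the functor $(F_\kappa)\mapsto\bigoplus F_\kappa$ takes $\circ$ to $\otimes$. Hence $\bigoplus F_\kappa$ is locally $\otimes$-invertible, and so is a shifted rank one local system. In particular only one $F_\kappa$ is nonzero. Uniqueness follows from (a). ∎

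### 5.2. Construction of $W$

**Lemma 5.3.** *There is an invertible object over some dense open subset $S\subset\bar G$.*

*Proof.* The set of semisimple elements of $G$ is constructible. Let $Z$ be its interior in its closure. Then $Z$ is locally closed and stable under conjugation. Since semisimple elements are dense in $\bar G$, the image $\pi(Z)$ contains a dense open set $S$. By (F4), each fibre of $Z_S=Z\cap\pi^{-1}(S)\to S$ is a single $U$-conjugacy class.

Let $\alpha$ be the inclusion of $S$. Define $M=e*\Lambda_{Z_S}\in\mathcal A(\alpha)$ and $M'=e*\Lambda_{Z_S^{-1}}\in\mathcal A(\alpha^{-1})$. Fix $t\in Z_S$, with $U$-conjugacy class $\Omega$. The fibre of $M\circ M'$ at $\pi(t)$ is
$$X=e*\Lambda_\Omega*\Lambda_{\Omega^{-1}}.$$
The image of $\Omega\,\Omega^{-1}$ in $V$ is $(1-t)V$. By (F4), this meets $K\subset V^t$ only in $0$. By Lemma 5.1, $X$ is therefore a direct sum of shifts of $e$.

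Up to shift, the stalk of $X$ at $1$ is
$$R\Gamma_c\big(\{(x,y)\in\Omega^2:yx^{-1}\in H\},\ \mathcal L(yx^{-1})\big).$$
Project to $x\in\Omega$. By (F4), the fibre is the $H$-conjugacy class of $x$, which is the affine space $H/H^x$. The local system on this fibre pulls back to $\mathcal L(a\cdot xa^{-1}x^{-1})$ on $H$. That pullback is trivial because $\mathcal L$ is multiplicative and $x$-invariant. Since $H^x$ is connected, the local system on the fibre is itself trivial.

The $!$-direct image on $\Omega$ is thus a shifted $U$-equivariant sheaf of rank one. It is constant because $U^t$ is connected. As $\Omega$ is an affine space, the stalk of $X$ at $1$ has total dimension one.

It follows that $M\circ M'\cong F\boxtimes e$, where all stalks of $F$ have total dimension one. After shrinking $S$, $F$ is a shifted rank one local system. The same argument applies to $M'\circ M$. So $M$ has a left and a right inverse, and is invertible. ∎

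Let $\nu:\bar G^2\to\bar G$ be the multiplication.

**Proposition 5.4.** *There is a locally invertible $W\in\mathcal A(\mathrm{id})$ with $W_1\cong e$ and*
$$\mathrm{pr}_1^*W\circ\mathrm{pr}_2^*W\cong\nu^*W\quad\text{in }\mathcal A(\nu).\tag{4}$$
*Moreover, the pullback of $W$ under conjugation $G\times G\to G$ is isomorphic to $\Lambda\boxtimes W$.*

*Proof. Gluing.* Take $S$ and $M$ from Lemma 5.3. For $s\in S(k)$, the object $M*M_s$ is invertible over $Ss$. Since $S\cdot S=\bar G$, we obtain a finite cover of $\bar G$ by nonempty open sets $O_i$ carrying invertible objects $M_i$. All intersections of these sets are nonempty and connected.

Replace each $M_i$ by a suitable $e_\kappa*M_i[n]$, so that it differs from $M_1$ over $O_i\cap O_1$ only by a local system. By Lemma 5.2(b), we then have $M_i\cong\pi^*\mathcal E_{ij}\otimes M_j$ over $O_i\cap O_j$, where $(\mathcal E_{ij})$ is a cocycle. By Lemma 4.1(a), we can twist the $M_i$ so that they are isomorphic over all overlaps.

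Two complexes on open sets that are isomorphic on the intersection can be glued by a Mayer–Vietoris cone. Suppose that $M_1,\dots,M_r$ have been glued. Over the overlap with $O_{r+1}$, the result differs from $M_{r+1}$ by a triple $(\mathcal E,\kappa,n)$. This triple is trivial on the dense open set $O_1\cap O_{r+1}$, so it is trivial. We can therefore continue, and we obtain a locally invertible object $W$ over $\bar G$. Replacing it by some $e_\kappa*W[n]$, we arrange that $W_1\cong e$.

*Multiplicativity.* Both sides of (4) are locally invertible over $\bar G^2$, and they agree at $(1,1)$. By Lemma 5.2(b), they differ by some $c\in P(\bar G^2)$. Associativity of $\circ$ gives the cocycle identity of Lemma 4.1(b). Twisting $W$ by a local system on $\bar G$ therefore achieves (4).

*Equivariance.* For any morphism $g:S\to G$, conjugation by $g$ identifies $G_\alpha$ with $G_{g\alpha g^{-1}}$. These identifications respect the categories $\mathcal A$ and the product $\circ$. They respect the unit because $\mathcal L$ is $G$-equivariant.

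Hence the pullback of $W$ under $(g,x)\mapsto gxg^{-1}$ is a locally invertible object over $\mathrm{pr}_2:G\times\bar G\to\bar G$. So is $\Lambda\boxtimes W$, and the two agree over $\{1\}\times\bar G$. They therefore differ by some $\mathcal E\in P(G\times\bar G)$ that is trivial on $\{1\}\times\bar G$. Conjugating (4) gives $\mathcal E(g,ss')=\mathcal E(g,s)\mathcal E(g,s')$. By Lemma 4.1(c), $\mathcal E$ is trivial. ∎

Put $\Psi(F)=\pi^*F\otimes W$. Lemma 5.2(a) now gives the first equivalence of Theorem B.

### 5.3. Exactness

We first show that $W_s[-h]$ is perverse for every $s\in\bar G(k)$.

In $\mathcal A(s)\simeq\bigoplus_KD(\mathrm{pt})$, every morphism is the direct sum of an isomorphism and a zero map. So perverse truncation triangles split, and indecomposable objects are perverse up to shift. Let $X$ be the shift of $W_s$ for which $X[-h]$ is perverse. Let $X'\in\mathcal A(s^{-1})$ be its inverse, and choose $n$ so that $X'[-h-n]$ is perverse. By (F1),
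$$\operatorname{Hom}(X,X'^\vee[2h])=\operatorname{Hom}(e,\delta[2h])\ne0.$$
The left side is a group $\operatorname{Ext}^{-n}$ between perverse sheaves, so $n\le0$. Thus both $X$ and $X'$ lie in ${}^pD^{\ge-h}$.

Choose a section $Q\subset G$ of $G\to H\backslash G$, so that $G\cong H\times Q$. For $Y\in\{X,X'\}$ we have $Y\cong e\boxtimes Y_0=e*Y_0$ with $Y_0\in{}^pD^{\ge0}(Q)$. On $\mathcal A(\mathrm{id})$ we therefore have $(-)*Y\cong(-)*Y_0$. This functor preserves ${}^pD^{\ge0}$ by Artin's theorem, because $\mu$ is affine [BBD, 4.1.2].

The mutually inverse equivalences $(-)*X$ and $(-)*X'$ are both left t-exact, so both are t-exact. Hence $(-)*W_s$ is t-exact up to shift. By (4), it fixes the nonzero bounded object $W$, so the shift is zero. Therefore $W_s[-h]\cong e[-h]*W_s$ is perverse.

Now let $F$ be a perverse sheaf on $\bar G$. By generic base change, restriction to a general fibre commutes with perverse cohomology, up to the shift by the dimension of the base. By noetherian induction, we can therefore stratify $\bar G$ by smooth connected subvarieties $i:S\to\bar G$ such that:

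- the restriction $W_S$ becomes perverse after the shift $[\dim S-h]$;
- $i^*F$ and $i^!F$ have lisse cohomology sheaves.

The equivalences $\Phi_W$ and $\Phi_{W_S}$ commute with $i^*$ and $i_!$. Passing to right adjoints, they also commute with $i^!$. So
$$i^*\Psi(F)\cong\pi^*i^*F\otimes W_S,\qquad i^!\Psi(F)\cong\pi^*i^!F\otimes W_S.$$
The cohomology of $i^*F$ lies in degrees $\le-\dim S$, and that of $i^!F$ lies in degrees $\ge-\dim S$. Hence $\Psi(F)[-h]$ is perverse, and $\Psi[-h]$ is t-exact.

In particular, $W=\Psi(\Lambda)$ is perverse up to shift. By Proposition 5.4 and (F3), $W$ is an object of $eD_G(G)$.

### 5.4. End of the proof

Since $U$ is connected unipotent, $D_{\bar G}(\bar G)\simeq D_G(\bar G)$. The functor $\Phi_W$ and its right adjoint (3) lift to the $G$-equivariant categories. The forgetful functors are conservative, so the unit and counit remain isomorphisms. This gives the second equivalence.

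To see that $\Psi$ is monoidal, factor $\mu$ as $G\times G\to G_\nu\to G$. By (4), the $!$-direct image of $\Psi(F)\boxtimes\Psi(F')$ under the first map is $\pi^*(F\boxtimes F')\otimes\nu^*W$. The second map is a base change of $\nu$. The projection formula therefore gives a functorial isomorphism
$$\Psi(F)*\Psi(F')\cong\Psi(F*F').$$
Both sides of (4) are shifted perverse sheaves, so (4) is $G$-equivariant by (F3). The same construction thus works in the equivariant categories.

The two isomorphisms over $\bar G^3$ obtained from (4) differ by an automorphism of a locally invertible object. By Lemma 5.2(a), this automorphism is a scalar. Restricting to $(1,1,1)$ shows that the scalar is $1$, because every isomorphism $e*e\cong e$ is associative [BD, §2.11]. Finally, $\Psi(\delta)\cong e$. This proves Theorem B. ∎

## 6. Proof of Theorem A

Let $G$ be any affine algebraic group with a Heisenberg pair $(H,\mathcal L)$, and put $e=e_{\mathcal L}$. The pair is also Heisenberg for every subgroup containing $G^\circ$.

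Apply Theorem B to $G^\circ$, with $\bar G=G^\circ/U$, and define
$$\Sigma\Big(\bigoplus_\kappa e_\kappa*\Psi(F_\kappa)\Big)=\bigoplus_\kappa F_\kappa.$$
This gives functors $eD_U(G^\circ)\to D(\bar G)$ and $eD_{G^\circ}(G^\circ)\to D_{\bar G}(\bar G)$ that kill no nonzero object. They satisfy $\Sigma\Psi\cong\mathrm{id}$. Since the $e_\kappa$ are central by (F2), we also have $\Sigma(X*Y)\cong\Sigma X*\Sigma Y$.

For $\gamma\in\pi_0(G)$ and a complex $X$ on $G$, let $X^\gamma$ denote the direct summand of $X$ supported on the component $\gamma$.

**Proposition 6.1.** *No nonzero object of $eD_G(G)$ is nilpotent under convolution.*

*Proof.* It suffices to rule out a nonzero $X$ with $X*X=0$. Choose a coset $Ux$ on which $X$ is nonzero, and let $C\in eD_U(G)$ be the restriction of $X$ to that coset. Put $C'=e*C^\vee$.

By (F1), $C'*C\cong C^\vee*C$ is nonzero. It is supported on $U$, so by Lemma 5.1 it has a summand $e_\kappa[n]$. Let $\gamma$ be the component containing $x$, and put
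$$A=X^\gamma*C'\in eD_U(G^\circ).$$
Then $A\neq0$, because $A*C$ has the nonzero summand $X^\gamma*e_\kappa[n]$.

For every $Y\in D(G)$, the object $A*Y*A$ is a summand of
$$X*C'*Y*X*C'\cong X*X*C'*Y*C'=0,$$
where we have used (F2). Taking $Y=\Psi(F)$ gives $\Sigma A*F*\Sigma A=0$ for all $F\in D(\bar G)$. This contradicts Proposition 3.5. ∎

**Theorem 6.2.** *The only idempotents in $eD_G(G)$ are $0$ and $e$. Equivalently, $e$ is minimal.*

*Proof.* First let $f$ be an idempotent in $eD_{G^\circ}(G^\circ)$. By Proposition 3.4, $\Sigma f$ is $0$ or $\delta$. Hence $f$ is $0$ or some $e_\kappa$, and idempotence forces $\kappa=0$. This settles the connected case.

Now let $f\in eD_G(G)$ be an idempotent. In $D_{G^\circ}(G)$ we have
$$f^\gamma\cong\bigoplus_{\alpha\beta=\gamma}f^\alpha*f^\beta.\tag{5}$$
Write $f_0$ for the component of $f$ on $G^\circ$. By (5), $f_0*f_0$ is a summand of $f_0$. So each convolution power of $f_0$ is a summand of the previous one. By Krull–Schmidt, these powers stabilize at an idempotent $f_\infty$, with $f_0*f_\infty\cong f_\infty$. By the connected case, $f_\infty$ is $0$ or $e$.

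Suppose that $f_\infty=0$. If $\gamma$ has order $n$, then the $n$-th convolution power of $f^\gamma$ is a summand of $f_0$. Hence $f^\gamma$ is nilpotent. It is equivariant for the subgroup generated by $G^\circ$ and $\gamma$. Proposition 6.1, applied to that subgroup, gives $f^\gamma=0$. Thus $f=0$.

Suppose that $f_\infty\cong e$. Then $f_0\cong f_0*f_\infty\cong e$. For $\gamma\ne1$, formula (5) shows that $f^\gamma\oplus f^\gamma$ is a summand of $f^\gamma$, so $f^\gamma=0$. Therefore $f$ and $e$ have the same underlying complex, which is a shifted simple perverse sheaf. It follows that $f\cong e\otimes\lambda$ for a unique character $\lambda$ of $\pi_0(G)$. Idempotence gives $\lambda^2=\lambda$, so $f\cong e$. ∎

*Proof of Theorem A.* Parts (a) and (b) follow from Theorem 6.2 and (R3).

For (c), use (R4) to choose an admissible pair with $e_{\mathcal L}*X\ne0$. The complex $f_{\mathcal L}$ is the $!$-direct image of a complex on $G/G'\times G$ whose restriction to $\{gG'\}\times G$ is the conjugate ${}^ge_{\mathcal L}$. Condition 3 of admissibility gives $e_{\mathcal L}*{}^ge_{\mathcal L}=0$ for $g\notin G'$ [De1, Lemma 2.14]. Hence $e_{\mathcal L}*f_{\mathcal L}\cong e_{\mathcal L}$, and so $f_{\mathcal L}*X\ne0$.

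For (d), choose a pair with $f_{\mathcal L}*X\neq0$. By the monoidal equivalence in (a) and Proposition 6.1 applied to $G'$,
$$f_{\mathcal L}*X*X\cong(f_{\mathcal L}*X)*(f_{\mathcal L}*X)\ne0.$$
Hence $X*X\ne0$. ∎

**Remark.** If a minimal idempotent $f$ comes from a pair with connected normalizer $G'$, Theorems A and B together identify $fD_G(G)$ with $|K|$ copies of the equivariant derived category of the reductive group $G'/U$. Deshpande's further conjecture [De2, §1], on finite L-packets for general $G$ and their relation to characters of $G(\mathbb F_q)$, is not addressed here.
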